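\documentclass[10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\p}{\partial}
\allowdisplaybreaks

\begin{document}

\title[Vlasov--Poisson with conservative collisions]{Global well-posedness of the three-dimensional Vlasov--Poisson system with BGK or Dougherty collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The BGK operator and the Dougherty (nonlinear Fokker--Planck) operator are standard collision models for plasmas. Both conserve mass, momentum and energy. We prove that the three-dimensional Vlasov--Poisson system with either operator has unique global classical solutions for a class of arbitrarily large data. The force may be repulsive or attractive, and the domain may be the whole space or the torus. In the whole space, the model datum is a homogeneous profile from which the velocities $|v|\lesssim |x|^\gamma$ are removed. Lee, Park and Yun introduced this truncation to prove ill-posedness in exponential classes. We show that for algebraic profiles the resulting structure persists for all time, with temperature comparable to $|x|^{2\gamma}$. The field is controlled by a space-time $L^2$ bound on the density, which follows from compensated integrability. As a consequence, the Lions--Perthame theorem on propagation of moments extends to both collisional systems, with no lower bound on the data.
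\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Vlasov--Poisson system with conservative collisions}
Let $\Omega=\R^3$ or $\T^3$. We study the system
\begin{equation}\label{VP}
\p_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=Q(f),\qquad E=-\sigma\nabla G*\rho,\qquad f(0)=f_0,
\end{equation}
for a distribution function $f(t,x,v)\ge0$, with $x\in\Omega$ and $v\in\R^3$. Here $G$ is the Green function of $-\Delta$, with a neutralizing background on the torus. The force is repulsive for $\sigma=1$ and attractive for $\sigma=-1$. The density, bulk velocity and temperature are given by
\[
\rho=\int f\,dv,\qquad \rho u=\int vf\,dv,\qquad 3\rho T=\int|v-u|^2f\,dv.
\]
The collision term is either the operator of Bhatnagar, Gross and Krook \cite{BGK},
\begin{equation}\label{QBGK}
Q(f)=\M(f)-f,\qquad \M(f)=\frac{\rho}{(2\pi T)^{3/2}}\exp\Big(-\frac{|v-u|^2}{2T}\Big),
\end{equation}
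or the operator of Dougherty \cite{Dou},
\begin{equation}\label{QD}
Q(f)=\nabla_v\cdot\big(T\nabla_vf+(v-u)f\big).
\end{equation}
We set $Q(f)=0$ where $\rho=0$. Like the Boltzmann and Landau operators, both dissipate entropy, vanish on all local Maxwellians, and satisfy
\begin{equation}\label{inv}
\int(1,v,|v|^2)\,Q(f)\,dv=0.
\end{equation}

For $Q=0$, global classical solutions with large data were obtained by Pfaffelmoser \cite{Pf}, Lions and Perthame \cite{LP} and Schaeffer \cite{Sch}, and on the torus by Batt and Rein \cite{BR}. Bouchut \cite{Bou} treated the linear Fokker--Planck operator, which conserves only mass. For \eqref{QBGK} without a field, existence is due to Perthame \cite{Per}, and uniqueness under lower bounds to Perthame and Pulvirenti \cite{PP} and Mischler \cite{Mis}. With the three-dimensional Poisson field, Zhang \cite{Z1,Z2} constructed global weak solutions. For \eqref{QD}, weak solutions without a field are constructed in \cite{CG,CHY,CS}, and Bedrossian \cite{Bed} studied the coupled system near a Maxwellian. To our knowledge, global regularity and uniqueness for large data have remained open for both coupled systems in three dimensions.

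There are two difficulties. Collisions destroy compact support in $v$, which is the quantity estimated in \cite{Pf,Sch}. Moreover, $u$ and $T$ are quotients of moments, so upper bounds on $f$ do not control them where $\rho$ is small. In $\R^3$, finite mass makes such regions unavoidable.

\subsection{Two global existence theorems}
Our treatment of the second difficulty starts from an idea of Lee, Park and Yun \cite{LPY}. If the velocities $|v|\le R$ are deleted from a decaying profile, the density becomes small and the temperature becomes comparable to $R^2$. Taking $R=|x|^\gamma$, they built a short-time solution of the field-free BGK equation whose temperature grows like $|x|^{2\gamma}$, and deduced ill-posedness in exponential classes. We apply the same truncation to algebraic profiles. It makes the mass finite, and the radius of the hole gives a velocity scale at which the collision operator is uniformly nondegenerate.

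Write $\langle x\rangle=(1+|x|^2)^{1/2}$ and
\[
\ell(x)=\langle x\rangle^\gamma,\qquad w(x,v)=\big(\ell(x)^2+|v|^2\big)^{1/2}.
\]
Throughout the paper, $q$ and $\gamma$ satisfy
\begin{equation}\label{index}
q>7;\qquad 0<\gamma<1\ \text{ and }\ \gamma(q-6)>3\ \text{ if }\Omega=\R^3;\qquad \gamma=0,\ \ell\equiv1\ \text{ if }\Omega=\T^3.
\end{equation}
In particular, $w^{3-q}\in L^1_{x,v}$ and $\ell^{3-q}\in L^1_x\cap L^\infty_x$.

A \emph{classical solution} on $[0,\tau]$ is a continuous function on $[0,\tau]\times\Omega\times\R^3$ which solves \eqref{VP} pointwise for $t>0$ and satisfies, for some $C$,
\begin{equation}\label{class}
0\le f\le Cw^{-q},\qquad \rho\ge C^{-1}\ell^{3-q}.
\end{equation}
For \eqref{QBGK} we require $f\in C^1$. For \eqref{QD} we require that $f$ belong, locally in $\{t>0\}$, to the kinetic H\"older space $C^{2+\alpha}_{\rm kin}$ of \cite{IM} for some $\alpha>0$. Then $\nabla_vf$, $\nabla_v^2f$ and $(\p_t+v\cdot\nabla_x)f$ are continuous for $t>0$. A \emph{global} classical solution is one which is classical on every $[0,\tau]$. By Lemma \ref{lem:scale}, on each such interval
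\[
\rho\asymp\ell^{3-q},\qquad |u|\lesssim\ell,\qquad T\asymp\ell^2.
\]

\subsubsection{BGK collisions}
Here any positive profile outside the hole is enough.

\begin{theorem}[Vlasov--Poisson--BGK]\label{thm:1}
Let $Q$ be given by \eqref{QBGK} and let $\sigma=\pm1$. Assume that $f_0\ge0$, that $w^q\nabla^j_{x,v}f_0\in L^\infty$ for $j=0,1,2$, and that
\begin{equation}\label{lowBGK}
f_0(x,v)\ge\ell(x)^{-q}\,\varphi\big(|v|/\ell(x)\big)\qquad\text{for }|v|\ge R_0\ell(x),
\end{equation}
for some $R_0\ge1$ and some positive nonincreasing function $\varphi$. Then \eqref{VP} has a unique global classical solution. The functions $w^q\nabla_{x,v}^jf$, $j\le2$, are bounded on every finite time interval.
\end{theorem}

\subsubsection{Dougherty collisions}
Here the mechanism of \cite{LPY} feeds back on itself. A larger hole raises the temperature, and a higher temperature strengthens the diffusion, which may enlarge the hole. We show that for an algebraic tail this feedback is superlinear by at most a logarithm. Hence it cannot produce a singularity in finite time.

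\begin{theorem}[Vlasov--Poisson--Dougherty]\label{thm:2}
Let $Q$ be given by \eqref{QD} and let $\sigma=\pm1$. Assume that, for some $\lambda,\Lambda>0$ and $R_0\ge1$,
\begin{equation}\label{twosided}
0\le f_0\le\Lambda w^{-q},\qquad f_0(x,v)\ge\lambda|v|^{-q}\quad\text{for }|v|\ge R_0\ell(x),
\end{equation}
and that
\begin{equation}\label{smooth}
f_0\in C^2,\qquad \ell^jw^q\nabla^j_{x,v}f_0\in L^\infty\quad(j=1,2).
\end{equation}
Then \eqref{VP} has a unique global classical solution.
\end{theorem}

\begin{remark}
No smallness or symmetry is assumed. Let $\chi\ge0$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Both theorems apply to
\[
f_0=g+\varepsilon\langle v\rangle^{-q}\chi\big(|v|/\ell(x)\big)\qquad\text{and}\qquad f_0=g+\varepsilon w^{-q},
\]
for every $0\le g\in C_c^2$ and every $\varepsilon>0$. On the torus, Theorem \ref{thm:1} also covers every local Maxwellian with smooth parameters and positive density and temperature.
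\end{remark}

\subsection{Comparison with the collisionless theory}
For $Q=0$, Lions and Perthame \cite{LP} proved that velocity moments of order greater than $3$ propagate. The solutions above obey the conservation laws exactly, and their data are dense. Using them as approximations, we obtain the same conclusion in the presence of collisions.

\begin{theorem}[Propagation of moments]\label{thm:3}
Let $Q$ be given by \eqref{QBGK} or \eqref{QD}, and let $\sigma=\pm1$. Let $k\ge3$, $0\le f_0\in L^\infty$ and $\langle v\rangle^kf_0\in L^1$. Then \eqref{VP} has a global distributional solution $f\ge0$ such that, for every $\tau$,
\[
\operatorname*{ess\,sup}_{0\le t\le\tau}\Big(\|f(t)\|_{L^\infty}+\iint\langle v\rangle^kf(t)\,dxdv\Big)<\infty.
\]
If $k>6$, then $E$ is bounded on $[0,\tau]\times\Omega$.
\end{theorem}

In all three theorems, the field is controlled through the estimate
\[
\int_0^\tau\!\!\int_\Omega\rho^2\,dxdt\le C.
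\]
It is classical that $L^2$ control of $\rho$ suffices to continue collisionless solutions; see \cite{Rein}. We derive this estimate from the compensated integrability inequality of Serre, who also applied the inequality to the moment tensors of the Boltzmann and Vlasov--Poisson equations \cite{S1,S2}. The derivation uses only the conservation laws and the boundedness of $f$, so the form of the collision operator plays no further role.

For the Dougherty operator, our local theory combines barriers with De Giorgi and Schauder estimates. This scheme comes from Imbert and Mouhot \cite{IM} and Anceschi and Zhu \cite{AZ}. Their models have a fixed bulk velocity and temperature, so a fixed Maxwellian serves as a barrier. Our barriers have to follow the growing hole.

\begin{remark}
We do not prove uniqueness in Theorem \ref{thm:3}. For the Dougherty operator with Gaussian or compactly supported data, we obtain only the solutions of Theorem \ref{thm:3}. The collision frequency is constant throughout, and our bounds are not uniform as $t\to\infty$.
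\end{remark}

\noindent\textbf{Organization.} Section 2 collects technical lemmas. Section 3 proves the space-time estimate of the density. Theorems \ref{thm:1}, \ref{thm:2} and \ref{thm:3} are proved in Sections 4, 5 and 6, respectively.

\section{Technical lemmas}

Constants may always depend on $q$, $\gamma$ and $\Omega$. We write $\|\cdot\|_p$ for the $L^p$ norm. The function $\ell$ satisfies $\ell\ge1$ and $|\nabla\ell|\le1$. Hence
\begin{equation}\label{weight}
|v\cdot\nabla_xw|\le w,\qquad |\nabla_vw|\le1,\qquad |\nabla_v^2w|\le C/w.
\end{equation}

The following estimates for $E=-\sigma\nabla G*\rho$ are standard, and hold also for signed $\rho$; see \cite{Rein,BR}. Since $|\nabla G(x)|\le C|x|^{-2}$, we have $\|E\|_\infty\le C(a\|\rho\|_\infty+a^{-1/2}\|\rho\|_2)$ for every $a>0$. Optimizing in $a$ gives the first bound below, and the second is the Hardy--Littlewood--Sobolev inequality:
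\begin{equation}\label{field}
\|E\|_\infty\le C\|\rho\|_2^{2/3}\|\rho\|_\infty^{1/3},\qquad
\|E\|_r\le C\|\rho\|_p\quad\Big(\frac1r=\frac1p-\frac13,\ 1<p<3\Big).
\end{equation}
With constants depending on $\|\rho\|_1+\|\rho\|_\infty$, we also have
\begin{equation}\label{field2}
\|E\|_{C^\alpha}\le C_\alpha\quad(0<\alpha<1),\qquad \|\nabla E\|_\infty\le C\log(e+\|\nabla\rho\|_\infty).
\end{equation}

\begin{lemma}\label{lem:mom}
Let $f(v)\ge0$ be bounded, with finite energy and $\rho>0$. Put $\rho\Theta=\int(v-u)\otimes(v-u)f\,dv$. Then
\begin{align}
\rho&\le C\|f\|_\infty(\det\Theta)^{1/2}\le C\|f\|_\infty T^{3/2},\label{det}\\
\int|v|^jf\,dv&\le C\|f\|_\infty^{\frac{k-j}{k+3}}\Big(\int|v|^kf\,dv\Big)^{\frac{j+3}{k+3}}\qquad(0\le j\le k),\label{interp}\\
\rho&\le C\|f\|_\infty^{1-3/q}\,\big\||v|^qf\big\|_\infty^{3/q}.\label{interp2}
\end{align}
Moreover, for each fixed $x$ and with $C$ independent of $x$,
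\begin{equation}\label{PP}
\|\M(f)\|_\infty\le C\|f\|_\infty,\qquad \|w^q\M(f)\|_\infty\le C\|w^qf\|_\infty .
\end{equation}
\end{lemma}

\begin{proof}
The function $(v-u)\cdot\Theta^{-1}(v-u)$ has mean $3$ with respect to $f\,dv/\rho$. So at least half of the mass lies in the ellipsoid where it is at most $6$. This ellipsoid has volume $C(\det\Theta)^{1/2}$, and $\det\Theta\le T^3$. This proves \eqref{det}, and with it the first bound in \eqref{PP}. For \eqref{interp} and \eqref{interp2}, split the integral at $|v|=a$ and optimize in $a$.

Perthame and Pulvirenti \cite{PP} proved that $\|\langle v\rangle^q\M(F)\|_\infty\le C\|\langle v\rangle^qF\|_\infty$ for $q>5$. Applying this to $F(v)=f(\ell v)$ gives the second bound in \eqref{PP}.
\end{proof}

The next lemma says that the collision operators are nondegenerate at the velocity scale $\ell(x)$. The weight $w^2\asymp1+|x|^{2\gamma}+|v|^2$ in \eqref{lip} is the one used in the contraction argument of \cite{LPY}.

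\begin{lemma}\label{lem:scale}
Let $f(x,v)$ and $g(x,v)$ satisfy \eqref{class}. With constants depending on the constant in \eqref{class},
\begin{gather}
\rho_f\le C\ell^{3-q},\qquad |u_f|\le C\ell,\qquad C^{-1}\ell^2\le T_f\le C\ell^2,\qquad |E_f|\le C,\label{macro}\\
\frac{|u_f-u_g|}{\ell}+\frac{|T_f-T_g|}{\ell^2}+w^q|\M(f)-\M(g)|\le C\ell^{q-5}\int w^2|f-g|\,dv\le C\|w^q(f-g)\|_\infty.\label{lip}
\end{gather}
If $D_j=\|w^q\nabla_{x,v}^jf\|_\infty$, then
\begin{equation}\label{derM}
\|w^q\nabla_{x,v}\M(f)\|_\infty\le C(1+D_1),\qquad \|w^q\nabla_{x,v}^2\M(f)\|_\infty\le C(1+D_1^2+D_2).
\end{equation}
\end{lemma}

\begin{proof}
Fix $x$, freeze the number $\ell=\ell(x)$, and put $F(v)=\ell^qf(x,\ell v)$. The macroscopic fields of $F$ are $\ell^{q-3}\rho_f$, $u_f/\ell$ and $T_f/\ell^2$. Condition \eqref{class} becomes
\[
0\le F\le C\langle v\rangle^{-q},\qquad \rho_F\ge C^{-1}.
\]
These inequalities define a convex set independent of $x$. By \eqref{det}, the moments $\int(1,v,|v|^2)F\,dv$ of its elements lie in a compact subset of $\{\rho>0,\ T>0\}$. On that subset, $u_F$, $T_F$ and $\langle v\rangle^q\nabla_v^j\M(F)$ are smooth functions of the moments, with derivatives bounded uniformly in $v$. The mean value theorem and the chain rule give the estimates after scaling back. Each $v$-derivative contributes a factor $\ell^{-1}\le1$. The bound on $E_f$ follows from \eqref{field}.
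\end{proof}

For the Dougherty operator, \eqref{VP} takes the form
\begin{equation}\label{L}
\LL f=3f,\qquad \LL=\p_t+v\cdot\nabla_x-T\Delta_v-(v-U)\cdot\nabla_v,
\end{equation}
with $U=u+E$. We also use $\LL$ with prescribed continuous coefficients $T(t,x)\ge0$ and $U(t,x)$.

\begin{lemma}\label{lem:max}
Assume $T+|U|^2\le C\ell^2$. Let $D$ be relatively open in $(0,\tau]\times\Omega\times\R^3$. Let $g$ be continuous and bounded above on $\overline D$. If $(\LL-3)g\le0$ pointwise in $D$ and $g\le0$ on $\overline D\setminus D$, then $g\le0$.
\end{lemma}

\begin{proof}
By \eqref{weight}, $|\LL w^2|\le Cw^2$. So for $C'$ large and any $\delta>0$, the function $\tilde g=e^{-4t}(g-\delta e^{C't}w^2)$ satisfies $\LL\tilde g\le-\tilde g$. It tends to $-\infty$ at infinity. A positive maximum would be attained in $D$, and there $\LL\tilde g\ge0$. This is a contradiction. Let $\delta\to0$.
\end{proof}

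\section{Space-time estimate of the density}

\begin{proposition}\label{prop:L2}
Let $f$ be a classical solution on $[0,\tau']$, with $\tau'\le\tau$, for either collision operator. Then
\[
\sup_{t\le\tau'}\Big(\|f(t)\|_\infty+\iint\langle v\rangle^2f(t)\,dxdv\Big)+\int_0^{\tau'}\|\rho(t)\|_2^2\,dt\le C,
\]
where $C$ depends only on $\tau$ and on upper bounds for $\|f_0\|_\infty$ and $\iint\langle v\rangle^2f_0$.
\end{proposition}

We use the following theorem with $n=4$.

\begin{lemma}[Serre \cite{S1,S2}]\label{lem:Serre}
Let $S$ be an integrable, compactly supported field of symmetric positive semidefinite $n\times n$ matrices on $\R^n$. Suppose that its row-wise divergence is a finite measure, of total variation $\|\operatorname{Div}S\|$. Then
\[
\int_{\R^n}(\det S)^{\frac1{n-1}}\le c_n\|\operatorname{Div}S\|^{\frac n{n-1}}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:L2}]
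\textit{(i) The bound on $f$.} We have $\|f(t)\|_\infty\le e^{Ct}\|f_0\|_\infty$. For \eqref{QBGK} this follows from \eqref{PP} by integration along characteristics. For \eqref{QD} it follows from Lemma \ref{lem:max}.

\textit{(ii) The energy.} Since $w^3f\le Cw^{3-q}\in L^1$, we can take moments of order at most two. Cutoffs depending on $w/n$ are removed by \eqref{weight}, \eqref{macro} and dominated convergence. By \eqref{inv}, the mass is conserved and
\begin{equation}\label{cons}
\p_t\rho+\nabla_x\cdot(\rho u)=0,\qquad \p_t(\rho u)+\nabla_x\cdot\int v\otimes vf\,dv=\rho E.
\end{equation}
Also, $m_2=\iint|v|^2f$ satisfies $m_2'=2\int\rho u\cdot E\,dx$. The first law in \eqref{cons} gives $\p_tE=-\sigma\Pi(\rho u)$, where $\Pi$ is the $L^2$ projection onto gradients. Therefore $m_2+\sigma\|E\|_2^2$ is constant. By \eqref{field} and \eqref{interp},
\[
\|E\|_2^2\le C\|\rho\|_{6/5}^2\le C\|\rho\|_1^{7/6}\|\rho\|_{5/3}^{5/6}\le Cm_2^{1/2}.
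\]
So $m_2$ and $\|\rho\|_{5/3}$ are bounded, for either sign of $\sigma$. Since $1<3/2<5/3$,
\begin{equation}\label{force}
\int\rho|E|\,dx\le\|\rho\|_{3/2}\|E\|_3\le C\|\rho\|_{3/2}^2\le C.
\end{equation}

\textit{(iii) Compensated integrability.} Define
\[
S_0=\int(1,v)\otimes(1,v)f\,dv=\rho\begin{pmatrix}1&u^{\mathsf T}\\u&u\otimes u+\Theta\end{pmatrix}.
\]
By \eqref{det}, $\det S_0=\rho^4\det\Theta\ge c\rho^6\|f\|_\infty^{-2}$. By \eqref{cons}, $\operatorname{Div}_{t,x}S_0=(0,\rho E)$.

Let $\zeta\in C_c^\infty(\R^3)$ satisfy $0\le\zeta\le1$ and $|\nabla\zeta|\le1$. If $\Omega=\R^3$, take $\zeta=1$ on an arbitrarily large ball. If $\Omega=\T^3$, extend $f$ periodically and fix one $\zeta$ equal to $1$ on a period cell. The tensor $S=\mathbf 1_{(0,\tau')}(t)\zeta(x)S_0$ satisfies
\[
\|\operatorname{Div}S\|\le C(1+\tau)\sup_t\iint\langle v\rangle^2f\,dxdv+C\int_0^{\tau'}\!\!\int\rho|E|\,dxdt\le C,
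\]
by \eqref{force}. Lemma \ref{lem:Serre} now gives
\[
\int_0^{\tau'}\!\!\int\zeta^{4/3}\rho^2\,dxdt\le C\|f\|_\infty^{2/3}\int(\det S)^{1/3}\le C.\qedhere
\]
\end{proof}

\section{Well-posedness theory of the Vlasov--Poisson--BGK system}

In this section $Q$ is given by \eqref{QBGK}, and $\|g\|_*=\|w^qg\|_\infty$. The local theory is as follows.

\begin{proposition}\label{prop:locBGK}
Let $f_0$ satisfy the hypotheses of Theorem \ref{thm:1}. There is a unique classical solution on an interval $[0,\tau_0]$, where $\tau_0>0$ depends only on an upper bound for $\|f_0\|_*$. The norms $\|\nabla_{x,v}^jf(t)\|_*$, $j\le2$, are bounded on this interval. Moreover, $f(\tau_0)$ again satisfies the hypotheses of Theorem \ref{thm:1}.
\end{proposition}

We first deduce the global result.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:1}}]
By Proposition \ref{prop:locBGK}, it suffices to bound $Y(t)=\|f(t)\|_*$ on bounded intervals of existence. Along characteristics, \eqref{weight} and \eqref{PP} give
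\[
\frac d{dt}(w^qf)\le q(w+|E|)w^{q-1}f+CY\le CY+q\|E\|_\infty\|f\|_\infty^{1/q}Y^{1-1/q}.
\]
By \eqref{field}, \eqref{interp2} and the bound on $\|f\|_\infty$, we have $\|E\|_\infty\le C\|\rho\|_2^{2/3}Y^{1/q}$. Therefore
\[
Y(t)\le Y(0)+C\int_0^t\big(1+\|\rho(s)\|_2^{2/3}\big)Y(s)\,ds.
\]
Proposition \ref{prop:L2} and Gr\"onwall's lemma complete the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:locBGK}]
If $(\p_t+v\cdot\nabla_x+E\cdot\nabla_v+1)g=h$, then integration along characteristics and \eqref{weight} give
\begin{equation}\label{transport}
\|g(t)\|_*\le\|g(0)\|_*+\int_0^t\Big(q(1+\|E\|_\infty)\|g\|_*+\|h\|_*\Big)ds.
\end{equation}
Put $f^0(t)=f_0$. Let $E^n$ be the field of $f^n$, and define $f^{n+1}\ge0$ by
\[
(\p_t+v\cdot\nabla_x+E^n\cdot\nabla_v+1)f^{n+1}=\M(f^n),\qquad f^{n+1}(0)=f_0.
\]
The bounds in (i)--(iii) are proved together by induction on $n$.

\textit{(i) Upper bound.} By \eqref{field} and \eqref{PP}, $\|E^n\|_\infty+\|\M(f^n)\|_*\le C\|f^n\|_*$. So \eqref{transport} gives $\|f^n(t)\|_*\le2\|f_0\|_*$ on $[0,\tau_0]$, where $\tau_0\le1$ depends only on a bound for $\|f_0\|_*$. In particular, $\|E^n\|_\infty\le P$ for some constant $P$.

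\textit{(ii) Lower bound.} Let $a\ge2P$, and let $a\ell(x)\le|v|\le2a\ell(x)$. The characteristic through $(t,x,v)$ starts at a point $(X,V)$ with
\[
\tfrac12a\ell(x)\le|V|\le3a\ell(x),\qquad |X-x|\le3a\ell(x).
\]
Hence $|\ell(X)-\ell(x)|\le(3a\ell(x))^\gamma$. Since $\gamma<1$ and $\ell\ge1$, this implies
\[
C_a^{-1}\ell(x)\le\ell(X)\le\big(1+(3a)^\gamma\big)\ell(x).
\]
For all large $a$ we therefore have $|V|\ge R_0\ell(X)$, and \eqref{lowBGK} gives
\[
f^{n+1}(t,x,v)\ge e^{-t}f_0(X,V)\ge c_a\ell(x)^{-q}.
\]
Letting $a$ run over large powers of $2$, we see that all $f^n(t)$ satisfy \eqref{lowBGK} with one new pair $(R_0,\varphi)$. In particular, \eqref{class} holds uniformly in $n$.

\textit{(iii) Derivatives.} Let $D_j^n(t)=\|\nabla_{x,v}^jf^n(t)\|_*$. Differentiate the equation and use \eqref{transport}, \eqref{field2} and \eqref{derM}. This gives
\[
D_1^{n+1}(t)\le D_1(0)+C\int_0^t\Big(\log(e+D_1^n)\,D_1^{n+1}+1+D_1^n\Big)ds.
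\]
So every $D_1^n$ is bounded by the solution of $D'=C(D\log(e+D)+1+D)$ with $D(0)=D_1(0)$. This solution is global. Next, \eqref{field} applied to $\nabla^2\rho^n$ gives $\|\nabla^2E^n\|_\infty\le CD_2^n$. Therefore
\[
D_2^{n+1}(t)\le D_2(0)+C\int_0^t\big(1+D_2^n+D_2^{n+1}\big)ds,
\]
and $D_2^n$ is also bounded uniformly on $[0,\tau_0]$.

\textit{(iv) Convergence and uniqueness.} The difference $h^n=f^{n+1}-f^n$ solves the transport equation with field $E^n$ and source
\[
\M(f^n)-\M(f^{n-1})-(E^n-E^{n-1})\cdot\nabla_vf^n.
\]
By \eqref{lip}, \eqref{field} and (iii), the source has norm at most $C\|h^{n-1}\|_*$. Hence $\|h^n(t)\|_*\le C\int_0^t\|h^{n-1}\|_*\,ds$, and $f^n$ converges in $\|\cdot\|_*$, uniformly on $[0,\tau_0]$. The limit $f$ solves \eqref{VP} and inherits (i)--(iii). Its $(x,v)$-gradient is continuous by interpolation, so $f\in C^1$ by the equation.

If $g$ is another classical solution, then $g-f$ solves the transport equation with field $E_g$ and source $\M(g)-\M(f)-(E_g-E_f)\cdot\nabla_vf$. The same estimate gives $g=f$.
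\end{proof}

\section{Well-posedness theory of the Vlasov--Poisson--Dougherty system}

In this section $Q$ is given by \eqref{QD}. Theorem \ref{thm:2} rests on three statements.

\begin{proposition}[A priori estimate]\label{prop:apriori}
Let $f_0$ satisfy \eqref{twosided}, and let $f$ be a classical solution on $[0,\tau']$ with $\tau'\le\tau$. Then every $f(t)$ satisfies \eqref{twosided}, with new constants depending only on $\lambda,\Lambda,R_0$ and $\tau$.
\end{proposition}

\begin{proposition}[Uniqueness]\label{prop:unique}
Let $f$ be a classical solution on $[0,\tau]$ whose datum satisfies \eqref{smooth}. Let $g$ be a classical solution on $[t_1,t_2]\subset[0,\tau]$ with $g(t_1)=f(t_1)$. Then $g=f$ on $[t_1,t_2]$.
\end{proposition}

\begin{proposition}[Local existence]\label{prop:locD}
Let $f_0$ be continuous and satisfy \eqref{twosided}. There is a classical solution on $[0,\tau_0]$, where $\tau_0>0$ depends only on $\lambda,\Lambda$ and $R_0$.
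\end{proposition}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:2}}]
Propositions \ref{prop:unique} and \ref{prop:locD} give a unique maximal classical solution on some $[0,t^*)$. Suppose $t^*<\infty$. By Propositions \ref{prop:apriori} and \ref{prop:locD}, we can restart from any $f(t_1)$, $t_1<t^*$, with a lifespan independent of $t_1$. By Proposition \ref{prop:unique}, the new solution agrees with $f$ where both are defined. For $t_1$ close to $t^*$, it extends $f$ beyond $t^*$. This is a contradiction.
\end{proof}

\subsection{Growth of the hole and the proof of Proposition \ref{prop:apriori}}
For $b\ge1$, define
\[
R_b(x)=b\,\langle x/b\rangle^\gamma,
\]
so that $R_b=b$ on the torus. Direct differentiation gives the first two relations below. The third follows from the second, since $R_1=\ell$.
\begin{equation}\label{R}
|\nabla_xR_b|\le1,\qquad 1-\gamma\le\frac{\p\log R_b}{\p\log b}\le1,\qquad b^{1-\gamma}\ell\le R_b\le b\ell,\qquad R_b\ge b.
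\end{equation}
The dilation in $x$ keeps the Lipschitz constant bounded while the hole grows. This is what controls the transport term, and it is the reason for requiring $\gamma<1$.

\begin{lemma}\label{lem:barrier}
There are constants $\mu,N\ge1$, depending only on $q$, with the following property. Let $f\ge0$ be bounded and continuous, and solve $\LL f=3f$ pointwise for $0<t\le\tau$. Assume that its datum satisfies \eqref{twosided}. Let $b(t)$ be continuous and piecewise $C^1$, and put $R=R_{b(t)}(x)$. Suppose that, for a piecewise continuous function $\kappa(t)$,
\begin{equation}\label{hyp}
b(0)=b_0:=\max\{e,R_0^{1/(1-\gamma)}\},\qquad (1-\gamma)\frac{b'}b=N\kappa,\qquad \kappa\ge\log b,\qquad T+|U|^2\le\kappa R^2.
\end{equation}
Then
\begin{equation}\label{bar1}
f\le\Lambda e^{\mu t}b^q(R^2+|v|^2)^{-q/2}.
\end{equation}
Moreover, where $y:=|v|/R\ge1$,
\begin{equation}\label{bar2}
\lambda e^{-\mu t}(1-y^{-2})|v|^{-q}\le f\le\Lambda e^{\mu t}\Big(2|v|^{-q}+(b/R)^qe^{1-y^2}\Big).
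\end{equation}
\end{lemma}

\begin{proof}
Write $r=|v|$. By \eqref{R} and \eqref{hyp}, we have $\kappa\ge1$ and $N\kappa\le\p_tR/R\le b'/b$. Lemma \ref{lem:max} is applied successively on the intervals where $b$ is $C^1$. The constants $C,C_1,C_2$ below depend only on $q$. We take
\[
\mu=C_1+C_2+2q+3,\qquad N=\max\{\mu,\ q(q+2)+3\}.
\]

\textit{(i) Proof of \eqref{bar1}.} Let $\Psi=b^q(R^2+r^2)^{-q/2}$ and $\theta=r^2/(R^2+r^2)$. Then
\begin{gather*}
\p_t\Psi\ge qN\kappa\theta\,\Psi,\qquad |v\cdot\nabla_x\Psi|\le q\Psi,\qquad T\Delta_v\Psi\le q(q+2)\kappa\theta\,\Psi,\\
(v-U)\cdot\nabla_v\Psi\le q\sqrt{\kappa\theta}\,\Psi\le q(1+\kappa\theta)\Psi.
\end{gather*}
Since $N\ge q+3$, we get $\LL\Psi\ge-2q\Psi$. So $\Lambda e^{\mu t}\Psi$ is a supersolution of $\LL-3$. Also $\Psi\ge w^{-q}$, because $R\le b\ell$. Lemma \ref{lem:max} gives \eqref{bar1}.

\textit{(ii) The lower bound.} From now on $y\ge1$. For $p=q$ and $p=q+2$,
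\[
|\LL r^{-p}|=\Big|p(p-1)\frac T{r^2}-p+p\,\frac{U\cdot v}{r^2}\Big|\,r^{-p}\le C(1+\kappa y^{-2})r^{-p}.
\]
We also have $r^{-2}(\p_t+v\cdot\nabla_x)R^2\ge2N\kappa y^{-2}-2$. Since $y^{-2}r^{-q}=R^2r^{-q-2}$, it follows that
\begin{equation}\label{poly}
\LL\big((y^{-2}\pm1)r^{-q}\big)\ge\big((2N-C_1)\kappa y^{-2}-C_1\big)r^{-q}\ge(N\kappa y^{-2}-C_1)r^{-q}.
\end{equation}
Thus $\underline\Phi=\lambda e^{-\mu t}(1-y^{-2})r^{-q}\ge0$ satisfies
\[
\LL\underline\Phi\le\lambda e^{-\mu t}\big(C_1-\mu+(\mu-N\kappa)y^{-2}\big)r^{-q}\le0.
\]
It vanishes on $\{y=1\}$. At $t=0$ it lies below $f_0$, because $R_{b_0}\ge R_0\ell$. Lemma \ref{lem:max} on $\{y>1\}$ gives $f\ge\underline\Phi$.

\textit{(iii) The upper bound.} Let $\Gamma=(b/R)^qe^{1-y^2}$. Then
\[
\p_t\Gamma\ge2N\kappa y^2\Gamma,\qquad |v\cdot\nabla_x\Gamma|\le(q+2)y^3\Gamma,\qquad T\Delta_v\Gamma+(v-U)\cdot\nabla_v\Gamma\le6\kappa y^2\Gamma.
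\]
If $y^2\le2q\log b$, then $y\le2q\kappa$, and the choice of $N$ gives $\LL\Gamma\ge0$. If $y^2\ge2q\log b$, then $b^q\le e^{y^2/2}$, and so
\begin{equation}\label{Gtail}
y^3\Gamma\le R^{-q}y^3e^{1-y^2/2}\le Cr^{-q}.
\end{equation}
In both cases $\LL\Gamma\ge-C_2r^{-q}$. Together with \eqref{poly}, this shows that
\[
\overline\Phi=\Lambda e^{\mu t}\big((1+y^{-2})r^{-q}+\Gamma\big)
\]
is a supersolution of $\LL-3$ on $\{y>1\}$. It lies above $f$ at $t=0$ by \eqref{twosided}, and on $\{y=1\}$ by \eqref{bar1}. Hence $f\le\overline\Phi$.
\end{proof}

We record one consequence. If $b\le B$ on $[0,\tau]$, then $\ell\le R\le B\ell$. So the lemma shows that $f(t)$ satisfies \eqref{twosided} with $(\lambda,\Lambda,R_0)$ replaced by
\begin{equation}\label{newconst}
\big(\tfrac12\lambda e^{-\mu\tau},\ \Lambda e^{\mu\tau}B^q,\ 2B\big).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
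In this proof, $c$, $C$ and $C_*$ depend only on $\lambda,\Lambda$ and $\tau$. The function $\beta(t)=\|\rho(t)\|_2^{4/3}$ is continuous, and $\int_0^{\tau'}\beta\,dt\le C$ by Proposition \ref{prop:L2}.

\textit{(i) The hole controls the coefficients.} Suppose that \eqref{bar1} and \eqref{bar2} hold at a time $t$, with some $b\ge e$. Integrating the lower bound over $2\le y\le3$ gives $\rho\ge cR^{3-q}$. By \eqref{Gtail}, $f\le C|v|^{-q}$ where $y^2\ge2q\log b$. Therefore
\[
|u|^2+3T=\frac1\rho\int|v|^2f\,dv\le2qR^2\log b+\frac{CR^{5-q}}\rho\le CR^2\log b.
\]
By \eqref{bar1}, $\rho\le Cb^qR^{3-q}\le Cb^3$. So \eqref{field} gives $|E|^2\le C\beta b^2\le C\beta R^2$. Hence, for some $C_*\ge1$,
\begin{equation}\label{close}
T+|U|^2\le C_*(\log b+\beta)R_b^2.
\end{equation}

\textit{(ii) Choice of $b$.} Define $b$ and $\kappa$ by
\[
(1-\gamma)(\log b)'=N\kappa,\qquad \kappa=8C_*(\log b+\beta),\qquad b(0)=b_0.
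\]
This equation is linear in $\log b$. So $b\le B$ on $[0,\tau']$, where $B$ depends only on $\lambda,\Lambda,R_0,\tau$. By \eqref{newconst}, it remains to prove that
\begin{equation}\label{claim}
T+|U|^2\le\kappa R_b^2\qquad\text{on }[0,\tau']\times\Omega.
\end{equation}

Let $t_1\in[0,\tau']$ be the largest time such that this inequality holds on $[0,t_1)$. Suppose $t_1<\tau'$. By \eqref{macro}, there is a finite $K\ge\log(2B)$ with $T+|U|^2\le K\ell^2$ on $[0,\tau']$. Put $\tilde\kappa=\kappa$ before $t_1$ and $\tilde\kappa=K$ afterwards, and let $\tilde b$ solve $(1-\gamma)\tilde b'=N\tilde\kappa\tilde b$ with $\tilde b(0)=b_0$.

For small $\delta>0$ we have $\tilde b\le2b$ on $[0,t_1+\delta]$. So $(\tilde b,\tilde\kappa)$ satisfies \eqref{hyp} on this interval. By Lemma \ref{lem:barrier}, \eqref{close} holds there with $\tilde b$ in place of $b$. Since $R_{\tilde b}\le2R_b$ and $\log\tilde b\le2\log b$, we obtain $T+|U|^2\le\kappa R_b^2$ up to time $t_1+\delta$. This contradicts the choice of $t_1$. So $t_1=\tau'$, and \eqref{claim} follows by continuity.
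\end{proof}

\subsection{The gradient estimate and the proof of Proposition \ref{prop:unique}}
We quote two local estimates. Let $\CC_r=(-r^2,0]\times B_{r^3}\times B_r$, and consider
\begin{equation}\label{model}
\p_tF+v\cdot\nabla_xF=a(t,x)\Delta_vF+A\cdot\nabla_vF+s\quad\text{in }\CC_1,\qquad K^{-1}\le a\le K,\quad |A|\le K.
\end{equation}
Below, $C^\alpha$ is the Euclidean H\"older space. On $\CC_1$ it embeds in $C^\alpha_{\rm kin}$.
\begin{itemize}
\item[(H)] (Golse, Imbert, Mouhot and Vasseur \cite{GIMV}.) There are $\alpha\in(0,1)$ and $C$, depending only on $K$, such that every bounded weak solution with $\nabla_vF\in L^2$ satisfies
\[
\|F\|_{C^\alpha(\CC_{1/2})}\le C\big(\|F\|_{L^\infty(\CC_1)}+\|s\|_{L^\infty(\CC_1)}\big).
\]
\item[(S)] (Imbert and Mouhot \cite[Theorem 3.9]{IM}; see also \cite[Proposition 3.1]{AZ}.) Let $0<\alpha<1$. If $a$ and $A$ have $C^\alpha$ norms at most $K$, then every solution $F\in C^{2+\alpha}_{\rm kin}$ satisfies
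\[
\|F\|_{C^{2+\alpha}_{\rm kin}(\CC_{1/2})}\le C(K,\alpha)\big(\|F\|_{L^\infty(\CC_1)}+\|s\|_{C^\alpha(\CC_1)}\big).
\]
The left side controls H\"older norms of $\nabla_vF$, $\nabla_v^2F$ and $(\p_t+v\cdot\nabla_x)F$.
\end{itemize}

\begin{lemma}\label{lem:grad}
Let $f$ be a classical solution on $[0,\tau]$ whose datum satisfies \eqref{smooth}. There are $\alpha>0$ and $C$ such that
\[
\ell^2|\nabla_vf|\le Ct^{(\alpha-1)/2}w^{1-q}\qquad\text{for }0<t\le\tau.
\]
\end{lemma}

\begin{proof}
Fix $(t_0,x_0,v_0)$. Put $\ell_0=\ell(x_0)$, $w_0=w(x_0,v_0)$, $\omega=w_0/\ell_0\ge1$ and $r_0=1/(8\omega)$. For $r\le r_0$, set
\[
F_r(t,x,v)=w_0^q\,f\big(t_0+r^2t,\ x_0+r^2tv_0+\ell_0r^3x,\ v_0+\ell_0rv\big).
\]
On the image of $\CC_1$ we have $\ell\asymp\ell_0$ and $w\asymp w_0$. Where the original time is positive, $F_r$ solves \eqref{model} with
\[
a=T/\ell_0^2,\qquad A=r(v_0+\ell_0rv-U)/\ell_0,\qquad s=3r^2F_r.
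\]
By \eqref{class} and \eqref{macro}, both $\|F_r\|_\infty$ and the constant $K$ are bounded independently of the base point.

\textit{(i) H\"older continuity of $f$.} Extend $f$, $T$ and $U$ to $t<0$ by their values at $t=0$. Since $f$ is continuous, the extension solves
\[
(\LL-3)f=\mathbf 1_{t<0}(\LL-3)f_0
\]
in distributions. The local energy inequality shows that $\nabla_vf$ is locally square integrable up to $t=0$. By \eqref{smooth}, the new source is at most $C(w/\ell)w^{-q}$ in absolute value. So it adds at most $Cr^2\omega\le C$ to $|s|$. Now (H) gives
\begin{equation}\label{holder}
\|F_{r_0}\|_{C^\alpha(\CC_{1/2})}\le C
\end{equation}
for all $t_0\in[0,\tau]$. We decrease $\alpha$ so that $\alpha\le1/4$ and $f$ is locally $C^{2+\alpha}_{\rm kin}$ for $t>0$.

\textit{(ii) H\"older continuity of the coefficients.} Let $t\le t_0$, and suppose that $d:=|t-t_0|+|x-x_0|/\ell_0\le1/2$. For $r=r_0$, the point $(t,x,v_0)$ has rescaled coordinates of size at most $Cd\omega^4$. Hence
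\[
|f(t,x,v_0)-f(t_0,x_0,v_0)|\le C(d\omega^4)^\alpha w_0^{-q}.
\]
This follows from \eqref{holder} if $d\omega^4$ is small, and from \eqref{class} otherwise. Since $4\alpha<q-5$, we can integrate in $v_0$ against $1$, $v_0$ and $|v_0|^2$. As in Lemma \ref{lem:scale}, the quantities $\ell_0^{q-3}\rho$, $u/\ell_0$ and $T/\ell_0^2$ change by at most $Cd^\alpha$ between $(t,x)$ and $(t_0,x_0)$. The same holds for $E/\ell_0$, by \eqref{field2} in space and by \eqref{field} applied to $\rho(t)-\rho(t_0)$. So $a$ and $A$ are bounded in $C^\alpha(\CC_1)$ for every $r\le r_0$.

\textit{(iii) The gradient.} Let $t_0>0$, $\eta=\frac12\min\{1,\sqrt{t_0}\}$ and $r=\eta r_0$. The image of $\CC_1$ now lies in $\{t>0\}$. By \eqref{holder},
\[
\|F_r-F_r(0)\|_{L^\infty(\CC_1)}+\|3r^2F_r\|_{C^\alpha(\CC_1)}\le C\eta^\alpha.
\]
Applying (S) to $F_r-F_r(0)$ gives $w_0^q\ell_0r\,|\nabla_vf(t_0,x_0,v_0)|\le C\eta^\alpha$. Since $r=\eta\ell_0/(8w_0)$, this is the claim.
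\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unique}]
The difference $h=g-f$ solves
\[
\p_th+v\cdot\nabla_xh=\nabla_v\cdot\big(T_g\nabla_vh+(v-U_g)h+J\big),\qquad J=(T_g-T_f)\nabla_vf-(U_g-U_f)f.
\]
Put $H(t,x)=\|w^4h\|_{L^2_v}$. By \eqref{class} and \eqref{index}, $\|H(t)\|_2$ is bounded. The Cauchy--Schwarz inequality gives $\int w^2|h|\,dv\le C\ell^{-1/2}H$. So \eqref{lip} and Lemma \ref{lem:grad} yield
\[
|J|\le Ct^{(\alpha-1)/2}\ell^{q-11/2}Hw^{1-q}+C|E_g-E_f|\,w^{-q}.
\]
Since $q>7$, we have $\int w^{10-2q}dv=C\ell^{13-2q}$. Therefore
\[
\int w^8\ell^{-2}|J|^2dv\le Ct^{\alpha-1}H^2+C|E_g-E_f|^2\ell^{9-2q}.
\]
By \eqref{field}, $\|E_g-E_f\|_6\le C\|\rho_g-\rho_f\|_2\le C\|H\|_2$. Also $\ell^{9-2q}\in L^{3/2}$. Hence
\begin{equation}\label{J}
\|w^4\ell^{-1}J\|_2^2\le Ct^{\alpha-1}\|H\|_2^2.
\end{equation}

Let $\phi_n=w^4\zeta(w/n)$, where $\zeta\in C_c^\infty(\R)$ equals $1$ near $0$. By \eqref{weight}, $|v\cdot\nabla_x\phi_n|+w|\nabla_v\phi_n|\le Cw^4$, uniformly in $n$. Test the equation with $\phi_n^2h$. The drift term contributes
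\[
\frac32\iint\phi_n^2h^2-\frac12\iint h^2(v-U_g)\cdot\nabla_v\phi_n^2\le C\|H\|_2^2,
\]
and the transport term obeys the same bound. The terms that are linear in $\nabla_vh$ are absorbed by $\iint T_g\phi_n^2|\nabla_vh|^2$, using $T_g\asymp\ell^2\le w^2$. We obtain
\[
\frac d{dt}\|\phi_nh\|_2^2\le C\|H\|_2^2+C\|w^4\ell^{-1}J\|_2^2.
\]
Integrate in time, use \eqref{J}, and let $n\to\infty$. This gives
\[
\|H(t)\|_2^2\le C\int_{t_1}^ts^{\alpha-1}\|H(s)\|_2^2\,ds.
\]
Since $s^{\alpha-1}$ is integrable, $H=0$.
\end{proof}

\subsection{The proof of Proposition \ref{prop:locD}}

\begin{proof}
\textit{(i) The linear problem.} Let $T>0$ and $U$ be smooth, with $T+|U|^2\le C\ell^2$. The stochastic differential equation associated with $\LL$ has smooth coefficients of at most linear growth, so it does not explode. The Feynman--Kac formula gives a bounded, continuous, nonnegative distributional solution of $\LL f=3f$ with datum $f_0$. It is smooth for $t>0$ by H\"ormander's theorem \cite{Hor}.

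\textit{(ii) A delayed scheme.} Let $0<\varepsilon<1$. Let $\eta_\varepsilon(t,x)$ be a smooth probability density supported in $\{\varepsilon<t<2\varepsilon,\ |x|<\varepsilon\}$. Put $f^\varepsilon=f_0$ for $t\le0$. For $t>0$, let $f^\varepsilon$ solve $\LL f^\varepsilon=3f^\varepsilon$, where $T$ and $U=u+E$ are computed from $\eta_\varepsilon*_{t,x}f^\varepsilon$. The coefficients up to time $(j+1)\varepsilon$ depend only on $f^\varepsilon$ up to time $j\varepsilon$. So this is a succession of linear problems.

Suppose that, up to time $j\varepsilon$, $f^\varepsilon$ satisfies \eqref{twosided} with the constants \eqref{newconst} for $\tau=1$ and $B=2b_0$. This is true for $j=0$. Since $\ell(x)\le2\ell(x')$ for $|x-x'|\le1$, the function $\eta_\varepsilon*f^\varepsilon$ satisfies \eqref{class} up to time $(j+1)\varepsilon$. By Lemma \ref{lem:scale}, the coefficients are smooth and
\[
K^{-1}\ell^2\le T,\qquad T+|U|^2\le K\ell^2,
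\]
where $K\ge\log(2b_0)$ depends only on $\lambda,\Lambda,R_0$. Choose $\tau_0\le1$ so that $b(t)=b_0e^{NKt/(1-\gamma)}\le2b_0$ on $[0,\tau_0]$. Lemma \ref{lem:barrier} with $\kappa=K$ gives the assumed bounds up to time $\min\{(j+1)\varepsilon,\tau_0\}$. By induction they hold on $[0,\tau_0]$, uniformly in $\varepsilon$.

\textit{(iii) The limit.} Fix $0<\delta<1$. For base points with $t_0\ge\delta$, repeat steps (i) and (ii) of the proof of Lemma \ref{lem:grad}, with $r_0$ replaced by $\sqrt\delta\,r_0$. The cylinders then lie in $\{t>0\}$, so neither the extension nor \eqref{smooth} is needed. We obtain H\"older bounds for $f^\varepsilon$, its moments and its field on $\{t\ge\delta\}$, uniformly in $\varepsilon$. Convolution with $\eta_\varepsilon$ preserves them on $\{t\ge2\delta\}$ when $2\varepsilon<\delta$. By (S), $f^\varepsilon$ is bounded in $C^{2+\alpha}_{\rm kin}$ on compact subsets of $\{t>0\}$ as $\varepsilon\to0$.

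Near $t=0$, fix $z_0=(x_0,v_0)$ and $\delta>0$. On $[0,\tau_0]\times B_1(z_0)$, the coefficients, $f^\varepsilon$ and $\LL f^\varepsilon$ are uniformly bounded. The maximum principle gives
\[
|f^\varepsilon(t,z)-f_0(z_0)|\le\delta+C_\delta|z-z_0|^2+C_\delta't,
\]
with constants independent of $\varepsilon$. So a subsequence converges locally uniformly on $[0,\tau_0]\times\Omega\times\R^3$. The coefficients converge to those of the limit by dominated convergence. The limit is a classical solution.
\end{proof}

\section{Propagation of moments for general data}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:3}}]
Choose $q>k+10$, and $\gamma=1/2$ if $\Omega=\R^3$. Then \eqref{index} holds and $w^{k+1-q}\in L^1_{x,v}$. Take $g_n\in C_c^\infty$ with $0\le g_n\le\|f_0\|_\infty$ and $\langle v\rangle^k(g_n-f_0)\to0$ in $L^1$. Let $f_n$ be the global classical solution with datum $g_n+w^{-q}/n$, given by Theorem \ref{thm:1} or Theorem \ref{thm:2}. The bounds of Proposition \ref{prop:L2} hold uniformly in $n$.

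\textit{(i) The moment estimate.} We drop the index $n$ and put $m_k=\iint|v|^kf$. Jensen's inequality gives
\begin{equation}\label{Jensen}
\rho(|u|^2+3T)^{k/2}\le\int|v|^kf\,dv.
\end{equation}
For \eqref{QBGK} and \eqref{QD}, respectively, $\int|v|^kQ(f)\,dv$ is at most
\[
C\rho(|u|^2+T)^{k/2}\qquad\text{and}\qquad C\int\big(T|v|^{k-2}+|u||v|^{k-1}\big)f\,dv.
\]
By \eqref{Jensen} and Young's inequality, both are at most $C\int|v|^kf\,dv$. Since $w^{k+1}f$ is integrable, we may take the $k$-th moment of \eqref{VP}. H\"older's inequality and \eqref{interp} with $j=k-1$ give
\[
m_k'\le Cm_k+C\|E\|_{k+3}\,m_k^{\frac{k+2}{k+3}}.
\]
Define $p$ by
\[
\frac1p=\frac13+\frac1{k+3}=\frac23\cdot\frac12+\frac13\cdot\frac3{k+3}.
\]
By \eqref{field} and \eqref{interp},
\[
\|E\|_{k+3}\le C\|\rho\|_p\le C\|\rho\|_2^{2/3}\|\rho\|_{(k+3)/3}^{1/3}\le C\|\rho\|_2^{2/3}m_k^{\frac1{k+3}}.
\]
Thus $m_k'\le C(1+\|\rho\|_2^{2/3})m_k$. By Proposition \ref{prop:L2}, $m_k$ is bounded on each $[0,\tau]$, uniformly in $n$.

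\textit{(ii) Compactness.} Along a subsequence, $f_n\rightharpoonup f$ weakly-$*$ in $L^\infty$ on bounded time intervals, and $f$ inherits the bounds. We use the averaging lemma of DiPerna, Lions and Meyer \cite{DLM} in the following form. Suppose that
\[
(\p_t+v\cdot\nabla_x)f_n=\sum_{|\nu|\le2}\p_v^\nu h_{n,\nu},
\]
with $f_n$ and $h_{n,\nu}$ bounded in $L^{3/2}_{\rm loc}$. Then $\int f_n\psi\,dv$ is relatively compact in $L^1_{\rm loc}$ for every test function $\psi$.

The hypothesis holds here. Indeed, $f_n$ and $\M(f_n)$ are bounded, and $E_n$ is bounded in $L^\infty_tL^3_x$. By \eqref{Jensen} with exponent $3$,
\[
\iint\big((T_n+|u_n|)f_n\big)^{3/2}dxdv\le C\iint\langle v\rangle^3f_n\,dxdv\le C.
\]
Since $k>2$, the contribution of large velocities is uniformly small. So the moments $\int(1,v,|v|^2)f_n\,dv$ converge to those of $f$ in $L^1_{\rm loc}$, and almost everywhere along a further subsequence.

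\textit{(iii) Passage to the limit.} The masses are bounded and $|\nabla G|\le C|x|^{-2}$. Hence $E_n\to E$ in $L^1_{\rm loc}$, and $E_nf_n\to Ef$ in distributions.

Fix a test function $\psi(t,x,v)$. On $\{\rho>0\}$ we have $u_n\to u$ and $T_n\to T>0$ almost everywhere. So, along a subsequence, $\int Q(f_n)\psi\,dv\to\int Q(f)\psi\,dv$ almost everywhere on this set. For \eqref{QD}, the derivatives are placed on $\psi$. At every point,
\[
\Big|\int Q(f_n)\psi\,dv\Big|\le C\int\langle v\rangle^2f_n\,dv.
\]
The right side converges in $L^1_{\rm loc}$, and its limit vanishes on $\{\rho=0\}$. Hence the collision term converges by dominated convergence, and $f$ solves \eqref{VP} with datum $f_0$.

Finally, if $k>6$, then $\rho$ is bounded in $L^1\cap L^{(k+3)/3}$, with $(k+3)/3>3$. Therefore $E$ is bounded.
\end{proof}

\end{document}
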